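\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{problem}[thm]{Problem}

\newcommand{\sE}{{\mathcal E}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Reductions of the $c_2$-invariant at all prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
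The $c_2$-invariant of a Feynman graph consists of a residue modulo $q$ for every prime power $q$.
In `Geometries in perturbative quantum field theory' O. Schnetz computes it for odd $q$ by quadratic denominator reduction and shows that nine variables can always be eliminated.

We extend quadratic denominator reduction to all prime powers. We then express the $c_2$ as a count of rigid frameworks in the plane.
This gives a tenth reduction and proves Schnetz's conjecture that the $c_2$ of a primitive graph with $h\geq6$ loops has dimension at most $2h-11$.
Except for wheels we obtain the bound $2h-7-t$, where $t\geq4$ is the number of 3-valent vertices.

The same method proves the completion conjecture of Brown and Schnetz for all prime powers, and even in the Grothendieck ring of varieties.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a graph with edges $\sE(G)$ and loop order (first Betti number) $h_1(G)$. Its graph polynomial is
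$$
\Psi_G=\sum_{T\,\rm span.\,tree}\;\prod_{e\notin T}\alpha_e.
$$
We write $[f]_q$ for the number of zeros of a polynomial $f$ in affine space over $\FF_q$.
If $G$ has three or more vertices then $q^2$ divides $[\Psi_G]_q$, and the $c_2$-invariant \cite{SFq,K3} is
$$
c_2^{(q)}(G)\equiv[\Psi_G]_q/q^2\mod q.
$$
The graph is {\em primitive} if $|\sE(G)|=2h_1(G)$ while $|\sE(g)|>2h_1(g)$ for all non-empty proper subgraphs $g$. These are the graphs whose Feynman period converges.
Their $c_2$ is used to detect the geometry behind the period. Primitive graphs with degrees $\leq4$ belong to $\phi^4$ theory.

To compute the $c_2$ one eliminates variables. The denominator reduction of \cite{Bperiods,K3} was refined by Schnetz \cite{S} to {\em quadratic} denominator reduction.
After $n$ steps it produces an integer polynomial ${}^n\Psi^2_G$ in $|\sE(G)|-n$ variables, see Definition \ref{defqdr}.
By Theorem 36 in \cite{S}, the $c_2$ at an odd prime power is, up to sign, the sum of the Legendre symbols of the values of ${}^n\Psi^2_G$.
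Remark 37 in \cite{S} adds $q=2$ and leaves $q=4,8,\ldots$ open. The same restriction appears in \cite{SY}.

Our first result removes it. If $F=P^2+4Q$ with $P,Q\in\ZZ[\alpha_1,\ldots,\alpha_N]$ we call $F$ a {\em discriminant} and set
\begin{equation}\label{Fq}
(F)_q=[y^2+Py-Q]_q-q^N.
\end{equation}
This number depends only on $F$ and $q$. For odd $q$ it is the Legendre sum of \cite{S}.

\begin{thm}\label{thmqdr}
Let $G$ be a connected graph with at least five edges and $2h_1(G)\leq|\sE(G)|$. Every quadratic $n$-invariant of $G$ is a discriminant, and for every prime power $q$,
$$
c_2^{(q)}(G)\equiv(-1)^{n-1}({}^n\Psi^2_G)_q\mod q.
$$
\end{thm}

The next question is how far one can reduce. Section 8 in \cite{S} provides nine reductions in general, and more in the presence of certain triangles or squares.
Schnetz expects that a tenth reduction always exists. He makes this precise with a notion of dimension (Definition 48 in \cite{S}).
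A {\em model} of a non-zero $c_2$ is a $d$-dimensional projective variety $Y$ over $\ZZ$ such that
\begin{equation}\label{model}
|Y(\FF_q)|\equiv1-(-1)^dc_2^{(q)}(G)\mod q
\end{equation}
for all prime powers $q$, where point-counts of varieties of smaller dimension are allowed as correction terms. The least possible $d$ is $\dim c_2(G)$.
As in Table 3 of \cite{S}, varieties need not be irreducible and their dimension is taken over $\QQ$.
Conjecture 56 in \cite{S} states that primitive graphs satisfy $\dim c_2(G)\leq2h_1(G)-11$, which is meaningful from six loops on. Nine reductions miss this bound by one.

We prove the conjecture, inside and outside $\phi^4$ theory, with no correction terms in (\ref{model}).
The bound improves by one for each 3-valent vertex beyond the four that are always present.

\begin{thm}\label{thmdim}
Let $G$ be a primitive graph with $h\geq6$ loops and $t$ vertices of degree 3. Assume that $G$ is not a wheel.
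\begin{enumerate}
\item There is an explicit discriminant $\Delta$ in $2h-10$ variables, homogeneous of degree $2(2h-10)$, such that $c_2^{(q)}(G)\equiv-(\Delta)_q\mod q$ for all prime powers $q$.
\item There is an explicit intersection $Y$ of two hypersurfaces in $(\PP^1)^{t-4}\times\PP^{2(h-t)-1}$ over $\ZZ$ which satisfies (\ref{model}) for all prime powers $q$, with
$$
d=2h-7-t.
$$
If the $c_2$ of $G$ is not identically zero then $Y$ has dimension $d$.
\end{enumerate}
\end{thm}

Wheels have $c_2\equiv-1$ (Example \ref{exwheel}), which has dimension zero. So they satisfy the conjectured bound as well.

Our third result concerns completion. A primitive $\phi^4$ graph arises from a 4-regular graph $\overline{G}$ by deleting a vertex, and its period does not depend on this vertex \cite{Scensus}.
Brown and Schnetz conjectured the same for the $c_2$ (Conjecture 4 in \cite{K3}). The census in \cite{S} assumes this completion conjecture.
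It was proved for $q=2$ by Yeats \cite{Y} and Hu and Yeats \cite{HY}, and for all primes by Panzer and Yeats \cite{PY}.
With the theorem of Esipova and Yeats \cite{EY} one gets it for $q=p^n$ modulo $p$, but not modulo $q$.
In \cite{PY} the case of prime powers is stated as open, and an approach by Martin sequences is announced as work in progress with F. Brown.

We prove the full conjecture by a different method. It works in the Grothendieck ring of schemes of finite type over $\ZZ$.
Let $\LL$ be the class of the affine line and let $[\Psi_G]$ be the class of the affine hypersurface $\Psi_G=0$.

\begin{thm}\label{thmcompl}
Let $v,w$ be vertices of a connected simple 4-regular graph $\overline{G}$. Then
$$
[\Psi_{\overline{G}-v}]\equiv[\Psi_{\overline{G}-w}]\mod\LL^3.
$$
In particular, $c_2^{(q)}(\overline{G}-v)\equiv c_2^{(q)}(\overline{G}-w)\mod q$ for all prime powers $q$.
\end{thm}

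Theorems \ref{thmdim} and \ref{thmcompl} have a common source. Deleting a 3-valent vertex of $G$ leaves a graph $H$ with $h$ vertices and $2h-3$ edges.
This is the edge count of a minimally rigid bar framework in the plane. We show that $-c_2^{(q)}(G)$ counts, modulo $q$, the placements of $H$ in $\FF_q^2$ which have three pinned vertices and carry no self-stress.
The absence of self-stresses is invariant under projective transformations. Moving the line at infinity gives completion invariance.
Moving the 3-valent vertices onto this line gives the reductions.

Several ingredients are taken from earlier work. The treatment of a 3-valent vertex follows \cite{Bperiods,K3}, and the deletion of two adjacent vertices of $\overline{G}$ is the setup of \cite{Y}.
Symmetric matrices with zeros prescribed by a graph were used to count points on graph hypersurfaces in \cite{BB}.
The comparison of resistances with conductances in Lemma \ref{lemdual} is related to Doryn's work on the dual graph polynomial \cite{D}.
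The polynomial that detects self-stresses is the pure condition of White and Whiteley \cite{WW}.

In Sections \ref{sectks} and \ref{sectqdr} we prove Theorem \ref{thmqdr}.
Section \ref{sectstress} relates the $c_2$ to stresses, and Section \ref{sectcompl} deduces Theorem \ref{thmcompl}.
Sections \ref{sectpure} and \ref{sectini} contain the proof of Theorem \ref{thmdim}. Section \ref{sectconj} lists what remains open.

\section{The Kronecker symbol for $\FF_q$}\label{sectks}
Throughout the article $q$ is an arbitrary prime power. Congruences between point-counts are modulo $q$. The zero polynomial is homogeneous of every degree.

\begin{thm}[Ax \cite{Ax}]\label{thmax}
If $N\geq1$ and $f\in\FF_q[\alpha_1,\ldots,\alpha_N]$ has degree $<N$ then $[f]_q\equiv0$.
\end{thm}

\begin{cor}\label{cortop}
Let $f\in\FF_q[\alpha_1,\ldots,\alpha_N]$ have degree $\leq N$ and let $f_N$ be its homogeneous part of degree $N$. Then $[f]_q\equiv[f_N]_q$.
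\end{cor}
\begin{proof}
The homogenization of $f$ to degree $N$ has $N+1$ variables and $(q-1)[f]_q+[f_N]_q$ zeros.
\end{proof}

Both statements also hold for the number of points where $f$ does not vanish. We denote this number by $|f\neq0|$.

For odd $q$ and $P=0$ the next lemma is Knop's theorem in the appendix of \cite{S}, where it is derived from results on Fano varieties.
Weighted estimates of this kind are also provided by \cite{AS}. We only need a substitution.

\begin{lem}\label{lemcw}
Let $N\geq1$ and $P,Q\in\FF_q[\alpha_1,\ldots,\alpha_N]$ with $\deg P<N$ and $\deg Q<2N$. Then $[y^2+Py-Q]_q\equiv0$.
\end{lem}
\begin{proof}
Substitute $y=y_1\cdots y_N$. A non-zero $y$ has $(q-1)^{N-1}$ preimages and zero has $q^N-(q-1)^N$. Modulo $q$ the point-count is therefore multiplied by $(-1)^{N-1}$.
The new polynomial has $2N$ variables and degree $2N$. Its top part $(y_1\cdots y_N)^2$ does not depend on $\alpha_1$, so its point-count is divisible by $q$. Now use Corollary \ref{cortop}.
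\end{proof}

\begin{defn}
For a discriminant $F=P^2+4Q$ and $\alpha\in\FF_q^N$ let
$$
\chi_F(\alpha)=|\{y\in\FF_q:y^2+P(\alpha)y=Q(\alpha)\}|-1,
$$
so that $(F)_q=\sum_\alpha\chi_F(\alpha)$.
\end{defn}

For $N=0$ this is the classical Kronecker symbol of an integer $F\equiv0,1\mod4$.

\begin{lem}\label{lemchi}
Let $F$ be a discriminant in $N$ variables.
\begin{enumerate}
\item The function $\chi_F$ does not depend on the choice of $P$ and $Q$. For odd $q$ it is the Legendre symbol of $F(\alpha)$.
\item Let $L$ be an integer polynomial. Then $\chi_{L^2F}=\chi_F$ where $L\neq0$ and $\chi_{L^2F}=0$ where $L=0$. In particular, $(L^2)_q=|L\neq0|$.
\item One can choose $P,Q$ with $2\deg P\leq\deg F$ and $\deg Q\leq\deg F$, both for the total degree and for the degree in each variable.
If $F$ is homogeneous of degree $2r$ then these $P$ and $Q$ are homogeneous of degrees $r$ and $2r$.
\item If $N\geq1$ and $\deg F<2N$ then $(F)_q\equiv0$.
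\end{enumerate}
\end{lem}
\begin{proof}
We have $F\equiv P(\alpha_1^2,\ldots,\alpha_N^2)\mod2$, so $F$ determines $P$ modulo 2. Replacing $P$ by $P+2R$ replaces $Q$ by $Q-PR-R^2$, which amounts to a shift of $y$ by $R$.
For odd $q$ the equation for $y$ is $(2y+P)^2=F$. This proves (1).

For (2) we use the pair $LP$, $L^2Q$. If $L\neq0$ we rescale $y$. If $L=0$ the equation is $y^2=0$. Moreover, $\chi_1=1$ because $y^2+y$ has two zeros.

For (3) we take $P$ with coefficients 0 and 1. Then the square of each monomial of $P$ occurs in $F$. Statement (4) follows from (3) and Lemma \ref{lemcw}.
\end{proof}

\section{Quadratic denominator reduction}\label{sectqdr}
\begin{defn}[Definition 34 in \cite{S}]\label{defqdr}
Let $F$ be an integer polynomial and let $\alpha$ be one of its variables. With $K=A\alpha^2+B\alpha+C$ and $L=D\alpha+E$, the reduction $F'$ of $F$ is defined in two cases:
\begin{align}
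F&=K^2,&F'&=B^2-4AC,\label{case1}\\
F&=KL^2,&F'&=AE^2-BDE+CD^2.\label{case2}
\end{align}
For a graph $G$ with ordered edges one starts from ${}^3\Psi^2_G=(\Psi^{13,23}\Psi^{1,2}_3)^2$. The quadratic invariant ${}^{n+1}\Psi^2_G$ is the reduction of ${}^n\Psi^2_G$ in $\alpha_{n+1}$, if one of the cases applies.
\end{defn}

Here $\Psi^{13,23}$ and $\Psi^{1,2}_3$ are Dodgson polynomials in $\alpha_4,\alpha_5,\ldots$. We need two facts about them. Their product is homogeneous of degree $2h_1(G)-3$, and under the assumptions of Theorem \ref{thmqdr},
\begin{equation}\label{start}
c_2^{(q)}(G)\equiv-[\Psi^{13,23}\Psi^{1,2}_3]_q
\end{equation}
for all prime powers (Corollary 28 and Theorem 29 in \cite{K3}, see Theorem 28 in \cite{S}).

In (\ref{case2}) a constant can be moved between $K$ and $L^2$ without changing $F'$. We may therefore assume that $L$ is zero or has coprime integer coefficients.
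By Gauss's lemma we may then take $K$ with integer coefficients in both cases.

\begin{lem}\label{lemstep}
Let $F$ be a discriminant in $N$ variables with reduction $F'$, and let $F_4$ be the coefficient of $\alpha^4$ in $F$. Then $F'$ and $F_4$ are discriminants in $N-1$ variables and
\begin{equation}\label{step}
(F)_q\equiv-(F')_q-(F_4)_q.
\end{equation}
If $\deg F\leq2N$ then $\deg F'\leq2(N-1)$ and $(F)_q\equiv-(F')_q$.
\end{lem}
\begin{proof}
For (\ref{step}) we fix the values of all variables except $\alpha$ and show that
\begin{equation}\label{pointwise}
\sum_{\alpha\in\FF_q}\chi_F\equiv-\chi_{F'}-\chi_{F_4}.
\end{equation}

In case (\ref{case1}) it is clear that $F'$ and $F_4=A^2$ are discriminants. The left hand side of (\ref{pointwise}) is $q$ minus the number of zeros of $K$.
If $A\neq0$, the substitution $y=A\alpha$ turns $K=0$ into $y^2+By=-AC$, so that there are $\chi_{F'}+1$ zeros.
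If $A=0$, there is one zero for $B\neq0$ and there are 0 or $q$ zeros for $B=0$. This number is congruent to $\chi_{F'}$.

In case (\ref{case2}) there is nothing to prove if $L=0$. Otherwise $L$ is non-zero modulo 2. Let $F=P_0^2+4Q_0$.
Modulo 2 the square $L^2$ divides $P_0^2$. By unique factorization $P_0\equiv LP\mod2$ for some integer polynomial $P$. Hence 4 divides $(K-P^2)L^2$, and by Gauss's lemma it divides $K-P^2$.
So, $K$ is a discriminant. Using Lemma \ref{lemchi} (3) we homogenize in $\alpha$ and get
$$
Ar^2+Brs+Cs^2=P(r,s)^2+4Q(r,s),
$$
where $P$ is a linear form and $Q$ is a quadratic form in $r,s$. The values at $(-E,D)$ and at $(1,0)$ are $F'$ and $A$. Thus $F'$ and $F_4=AD^2$ are discriminants.

Now fix the other variables and let $\chi(r,s)+1$ be the number of solutions of $y^2+P(r,s)y=Q(r,s)$. The function $\chi$ vanishes at the origin and is invariant under scaling by $\FF_q^\times$.
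The ternary form $y^2+Py-Q$ has $q^2+(q-1)\sum_{\PP^1}\chi$ zeros, so that $\sum_{\PP^1}\chi\equiv0$ by Theorem \ref{thmax}.
The left hand side of (\ref{pointwise}) is the sum of $\chi(\alpha,1)$ over all $\alpha$ with $D\alpha+E\neq0$.
If $D\neq0$ this sum omits the two points $(-E:D)$ and $(1:0)$ of $\PP^1$, where $\chi$ equals $\chi_{F'}$ and $\chi_{F_4}$.
If $D=0\neq E$ it omits only $(-E:D)$, and $\chi_{F_4}=0$. If $D=E=0$ all terms in (\ref{pointwise}) vanish. This proves (\ref{step}).

Finally let $\deg F\leq2N$. Both formulae for $F'$ lower the degree by at least 2. Moreover, $\deg F_4\leq2N-4$.
If $N=1$ then $F_4=0$. Otherwise $(F_4)_q\equiv0$ by Lemma \ref{lemchi} (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmqdr}]
The square ${}^3\Psi^2_G$ is a discriminant in $N=|\sE(G)|-3$ variables and has degree $\leq2N$. By (\ref{start}) and Lemma \ref{lemchi} (2) we have $c_2^{(q)}(G)\equiv({}^3\Psi^2_G)_q$.
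The theorem follows from Lemma \ref{lemstep} by induction.
\end{proof}

\begin{remark}
Remark 37 in \cite{S} considers the symbol which is 1 on all of $\FF_{2^n}^\times$. The reduction step fails for that symbol.
Take $q=8$ and $F=(\alpha^2+\alpha\beta+\beta^2)^2$, so that $(F)_8=63\equiv-1$ and $F'=-3\beta^2$.
The step requires $(F')_8\equiv1$. Definition (\ref{Fq}) gives $-7$ whereas the other symbol gives $7$.
\end{remark}

The following corollary proves Conjecture 55 in \cite{S}.

\begin{cor}\label{cordim}
Let $G$ be primitive with $h\geq3$ loops and non-zero $c_2$. If ${}^n\Psi^2_G$ exists for some $n<2h$ then $\dim c_2(G)\leq2h-n-1$.
\end{cor}
\begin{proof}
Let $N=2h-n$. The discriminant $F={}^n\Psi^2_G$ is homogeneous of degree $2N$. With $P,Q$ from Lemma \ref{lemchi} (3) and $y$ of weight $N$,
the equation $y^2+Py=Q$ defines a finite flat double cover $Y$ of $\PP^{N-1}$ over $\ZZ$. We get
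$$
|Y(\FF_q)|=|\PP^{N-1}(\FF_q)|+\frac{(F)_q}{q-1}\equiv1-(F)_q.
$$
Because $N-1$ and $n-1$ have the same parity, Theorem \ref{thmqdr} turns this into (\ref{model}).
\end{proof}

\section{Stresses and the $c_2$-invariant}\label{sectstress}
In this section and the next, $[X]$ is the class of a scheme (or a constructible set) in the Grothendieck ring over $\ZZ$ or over a field.
Congruences between classes are modulo $\LL$ unless stated otherwise. We describe schemes by their points in an arbitrary field $k$.
A reader who only needs the $c_2$ may take $k=\FF_q$, $\LL=q$, and $[X]=|X(\FF_q)|$.

We will constantly use the following standard fact, after cutting the base into pieces if necessary.

\begin{lem}
Let $X\to B$ be a morphism, $g\in\ZZ[\LL]$, and $r\geq1$. If the fiber over every point of $B$ has class $\equiv g\mod\LL^r$ over the residue field of that point, then $[X]\equiv g[B]\mod\LL^r$.
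\end{lem}
\begin{proof}
We may assume that $B$ is integral. At the generic point the congruence follows from finitely many isomorphisms and decompositions into open and closed parts.
These extend over a non-empty open subset of $B$. The claim follows by noetherian induction.
\end{proof}

In particular, a fiber can be dropped if it is empty or has an affine line as a factor.

From now on $G$ is a simple graph, not necessarily connected, with $h+1\geq5$ vertices and $2h$ edges. It has a 3-valent vertex $w$ with neighbors $a,b,c$.
The graph $H=G-w$ has vertex set $\sV$ and edge set $\sE$, where
$$
|\sV|=h\geq4,\qquad|\sE|=2h-3.
$$

\begin{defn}
Let $\sS$ be the space of symmetric $\sV\times\sV$ matrices $M$ with $M_{ij}=0$ whenever $i\neq j$ are not adjacent in $H$. The diagonal is free, so $\dim\sS=3h-3$.
A {\em stress} of a three-dimensional subspace $W\subseteq k^\sV$ is a matrix $M\in\sS$ with $MW=0$.
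We write $\br{abc}$ for the minor with rows $a,b,c$ of a $\sV\times3$ matrix whose columns are a basis of $W$. We define
$$
I=\{(M,W):M\text{ is a stress of }W,\ \br{abc}\neq0\},
$$
and $I(z)=\{(M,W)\in I:z\in W\}$ for $z\in k^\sV$.
\end{defn}

Let $\one=(1,\ldots,1)$. The goal of this section is the following theorem.

\begin{thm}\label{thmstress}
We have $[\Psi_G]\equiv-\LL^2[I(\one)]\mod\LL^3$.
\end{thm}

We orient the edges of $H$ and set $(\delta x)_e=x_i-x_j$ for an edge $e=ij$ and a function $x$ on $\sV$. A {\em flow} is a vector $\varphi\in k^\sE$ with $\delta^T\varphi=0$.
The space of flows has dimension $\geq|\sE|-(h-1)=h-2$. A map $\xi:\sV\to k^2$ is {\em pinned} if
$$
\xi_a=(1,0),\quad\xi_b=(0,1),\quad\xi_c=(0,0).
$$
A space $W\ni\one$ with $\br{abc}\neq0$ has a unique basis $x,y,\one$ for which $\xi=(x,y)$ is pinned.
A matrix in $\sS$ that annihilates $\one$ is the Laplacian of $H$ for unique conductances $\beta\in k^\sE$. Therefore
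\begin{equation}\label{I1}
I(\one)\cong\{(\beta,\xi):\xi\text{ is pinned and }(\beta_e(\delta\xi)_e)_{e\in\sE}\text{ is a pair of flows}\}.
\end{equation}
In the language of frameworks, $\beta$ is a self-stress of the placement $\xi$.

The graph polynomial is a function of resistances $\alpha\in k^\sE$. Let $\Lambda$ be the symmetric matrix
$$
\left(\begin{array}{cc}\operatorname{diag}(\alpha)&\delta\\\delta^T&0\end{array}\right)
$$
without the row and the column of the vertex $c$. The matrix tree theorem gives $\det\Lambda=\pm\Psi_H$, also for graphs with multiple edges, self-loops, or several components (Section 2 in \cite{S}).
The kernel of $\Lambda$ is
$$
\sN=\{(\varphi,x):\varphi\text{ is a flow},\ x_c=0,\ \alpha_e\varphi_e+(\delta x)_e=0\text{ for all }e\}.
$$
Let $\ev:\sN\to k^2$ be the map $(\varphi,x)\mapsto(x_a,x_b)$. Let $\Sigma_0$ be the set of $\alpha$ for which $\ev$ is not injective, and let $\Sigma_1$ be the set for which it is bijective.

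\begin{lem}[compare Section 3.2 in \cite{K3}]\label{lem3val}
We have $[\Psi_G]\equiv-\LL^2[\Sigma_1]\mod\LL^3$.
\end{lem}
\begin{proof}
Let $1,2,3$ be the edges at $w$. By Lemma 19 in \cite{S} (Example 32 in \cite{Bperiods}),
$$
\Psi_G=f_0(\alpha_1\alpha_2+\alpha_1\alpha_3+\alpha_2\alpha_3)-(f_2+f_3)\alpha_1-(f_1+f_3)\alpha_2-(f_1+f_2)\alpha_3+f_{123}
$$
with polynomials in the variables of $H$ that satisfy $f_0f_{123}=f_1f_2+f_1f_3+f_2f_3$. We fix $\alpha\in k^\sE$ and consider the zero locus in $\alpha_1,\alpha_2,\alpha_3$.

If $f_0\neq0$ we put $u_i=f_0\alpha_i-f_i$ and get $f_0\Psi_G=(u_1+u_3)(u_2+u_3)-u_3^2$. This cone has class $\LL^2$.
If $f_0=0$ and one of the three linear coefficients is non-zero we get a plane, again of class $\LL^2$.
On the remaining locus $\Sigma$ the fiber has class 0 or $\LL^3$. Hence
$$
[\Psi_G]\equiv\LL^2(\LL^{2h-3}-[\Sigma])\equiv-\LL^2[\Sigma]\mod\LL^3.
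$$

By contraction-deletion $f_0=\Psi_H$, and the linear coefficients are the graph polynomials of $H$ with two of the vertices $a,b,c$ identified.
Such an identification restricts the bilinear form $\Lambda$ to a hyperplane $\ell=0$, where $\ell$ is $x_a$, $x_b$, or $x_a-x_b$. The determinant of the restriction is $\ell^T\adj(\Lambda)\ell$.
If $\dim\sN\geq2$ then $\adj\Lambda=0$. If $\sN$ is spanned by $\omega\neq0$ then $\adj\Lambda$ is a non-zero multiple of $\omega\omega^T$.
So, $\alpha\in\Sigma$ if and only if either $\dim\sN\geq2$, or $\dim\sN=1$ and $\ev=0$. This means that $\Sigma$ is the disjoint union of $\Sigma_0$ and $\Sigma_1$.

It remains to show $[\Sigma_0]\equiv0$. Consider the triples $(\alpha,\varphi,x)$ with $(\varphi,x)\in\ker\ev$. Projecting to $\alpha$ shows that their class is $\equiv\LL^{2h-3}-[\Sigma_0]$.
For a fixed flow $\varphi$ we have $|\sE|$ homogeneous linear equations for the $|\sE|+h-3$ free entries of $(\alpha,x)$. Because $h\geq4$ the solution space has positive dimension. So the class of the triples is $\equiv0$.
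\end{proof}

We write $\wedge$ for the determinant of two vectors in $k^2$.

\begin{lem}\label{lemgl2}
Let $\psi$ be a linear map from a $k$-vector space of finite dimension $\geq3$ to the $2\times2$ matrices. Then $[\psi^{-1}(GL_2)]\equiv0$.
\end{lem}
\begin{proof}
A non-zero kernel splits off an affine line. Otherwise we may replace the space by its image, which is the space of all matrices or a hyperplane $\{g:\operatorname{tr}(Ag)=0\}$.
After multiplication by invertible matrices from both sides, the hyperplane consists of the triangular matrices if $A$ has rank 1 and of the symmetric matrices if $A$ has rank 2.
In the three cases the class is $\LL(\LL-1)(\LL^2-1)$, $\LL(\LL-1)^2$, and $\LL^3-\LL^2$.
\end{proof}

The next lemma passes from resistances to conductances. Together with Lemma \ref{lem3val} it proves Theorem \ref{thmstress}.

\begin{lem}\label{lemdual}
We have $[\Sigma_1]\equiv[I(\one)]$.
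\end{lem}
\begin{proof}
Let $T$ be the scheme of all $(\xi,J)$ where $\xi$ is pinned, $J:\sE\to k^2$ is a pair of flows, and
\begin{equation}\label{parallel}
(\delta\xi)_e\wedge J_e=0\quad\text{for all }e\in\sE.
\end{equation}
Let $T_1\subseteq T$ be the locus where some $J_e$ vanishes, and let $T_2\subseteq T$ be the locus where some $(\delta\xi)_e$ vanishes.

Consider the triples $(\alpha,\xi,J)$ with $(\xi,J)\in T$ and $\alpha_eJ_e+(\delta\xi)_e=0$ for all $e$.
The fiber over $\alpha$ is $\ev^{-1}(1,0)\times\ev^{-1}(0,1)$. It is empty or an affine space, and it is a point exactly if $\alpha\in\Sigma_1$.
The fiber over $(\xi,J)$ is also empty or an affine space, and it is a point exactly if $(\xi,J)\notin T_1$.
The latter argument also applies to the map from (\ref{I1}) to $T$ given by $J_e=\beta_e(\delta\xi)_e$, with $T_2$ in place of $T_1$. We obtain
$$
[\Sigma_1]\equiv[T]-[T_1],\qquad[I(\one)]\equiv[T]-[T_2].
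$$
We show that $[T_1]\equiv[T_2]\equiv0$. For any map $\xi$ and any pair of flows $J$ the left hand sides of (\ref{parallel}) add up to zero.
So, if one of these equations is trivial then all of them follow from $2h-5$ equations.

The fiber of $T_2$ over a fixed $\xi$ is thus defined by $2h-5$ homogeneous linear equations in a space of dimension $\geq2h-4$. Hence $[T_2]\equiv0$.

We split $T_1$ according to the span of the vectors $J_e$ in $k^2$. First fix $J$ such that all $J_e$ are multiples of a vector $\eta\neq0$.
The fiber over $J$ is empty or an affine space. It is not a point, because we can add multiples of $\eta$ to $\xi_s$ for a vertex $s\notin\{a,b,c\}$. This part of $T_1$ has class $\equiv0$.

On the rest of $T_1$ the two components of $J$ span a plane in $k^\sE$. We project to this plane and fix a basis $J^\circ$ of it. In the fiber we have $J=J^\circ g$ with $g\in GL_2$.
Put $\xi^\circ=\xi g^{-1}$. The rows of $g^{-1}$ are $\xi^\circ_a$ and $\xi^\circ_b$, so $\xi^\circ$ determines $(\xi,J)$. The fiber is therefore
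$$
\{\xi^\circ:\xi^\circ_c=0,\ (\delta\xi^\circ)_e\wedge J^\circ_e=0\text{ for all }e,\ \xi^\circ_a\wedge\xi^\circ_b\neq0\}.
$$
Because some $J^\circ_e$ vanishes, the linear conditions define a space of dimension at least $(2h-2)-(2h-5)=3$. By Lemma \ref{lemgl2} the fiber has class $\equiv0$.
\end{proof}

The stresses of a given $W$ form a vector space. Over $\FF_q$ we hence get the following formula.

\begin{cor}\label{corrigid}
Modulo $q$, the number of pinned maps $\xi:\sV\to\FF_q^2$ with no non-zero self-stress is $-c_2^{(q)}(G)$.
\end{cor}

\begin{ex}\label{exwheel}
Let $G$ be a wheel with hub $c$. Then $H$ is the cone with apex $c$ over a path of length $h-2$ from $a$ to $b$.
There is no non-zero self-stress if and only if $\xi_i\wedge\xi_j\neq0$ for all edges $ij$ of the path. The directions of the $\xi_i$ then form a walk in the complete graph on $\PP^1(\FF_q)$.
We recover the known result
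$$
c_2^{(q)}(G)\equiv-(q-1)^{h-3}\,\frac{q^{h-2}-(-1)^h}{q+1}\equiv-1.
$$
\end{ex}

\section{Proof of Theorem \ref{thmcompl}}\label{sectcompl}
The rows of a basis of $W$ place the vertices of $H$ in a projective plane. A vector $z\in W$ is a line in this plane, which we regard as the line at infinity.
The next lemma says that placements with a vertex of degree $\geq4$ at infinity do not contribute.

\begin{lem}\label{leminfty}
Let $s\in\sV$ have degree $\geq4$ in $G$ and let $z\in k^\sV$ with $z_s=0$. Then $[I(z)]\equiv0$.
\end{lem}
\begin{proof}
On the part of $I(z)$ where the coordinate $s$ vanishes on all of $W$, the entry $M_{ss}$ is free. This part has class $\equiv0$.

On the complement, the vectors in $W$ that vanish at $s$ form a plane $W'\subseteq k^{\sV\setminus s}$ which contains $z$.
The space $W$ is spanned by $W'$ and a vector $(x,1)$, where the last coordinate is $s$ and $x\in k^{\sV\setminus s}$ is unique modulo $W'$. We write
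$$
M=\left(\begin{array}{cc}M'&u\\u^T&\mu\end{array}\right),
$$
where $u$ is supported on the neighbors of $s$ in $H$. The condition $MW=0$ becomes
$$
M'W'=0,\qquad u=-M'x,\qquad\mu=-u^Tx,\qquad u^TW'=0.
$$
Because $M'$ is symmetric, the last equation follows from the first two.

We fix $(M',W')$ with $M'W'=0$. Then $x$ determines $u$ and $\mu$. Let $U\supseteq W'$ be the space of all $x$ for which $M'x$ is supported on the neighbors of $s$.
It is defined by $h-1-\deg_H(s)$ equations in $h-1$ variables, so that
$$
r=\dim U/W'\geq\deg_H(s)-2.
$$
The fiber over $(M',W')$ is the subset of $U/W'$ where the affine linear function $\br{abc}$ does not vanish.
If $s\notin\{a,b,c\}$ then $r\geq2$ and the fiber has class $0$, $\LL^r$, or $\LL^r-\LL^{r-1}$.
If $s\in\{a,b,c\}$ then $r\geq1$. In this case $\br{abc}$ is a minor of $W'$ and does not depend on $x$, so the fiber has class $0$ or $\LL^r$. All these classes are divisible by $\LL$.
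\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcompl}]
Because $\overline{G}$ is connected we may assume that $v$ and $w$ are adjacent. The theorem is trivial for $K_5$, so let $\overline{G}$ have $h+2\geq6$ vertices.
Then $G=\overline{G}-v$ has $h+1$ vertices, $2h$ edges, and the 3-valent vertex $w$.
Let $a',b',c'$ be the neighbors of $v$ in $H$. They may overlap with $a,b,c$. All vertices of $H$ other than $a',b',c'$ have degree 4 in $G$. We compute the class of
$$
\widetilde{I}=\{(M,W,z):(M,W)\in I,\ z\in W,\ z_{a'}z_{b'}z_{c'}\neq0\}
$$
in two ways.

First we project to $z$. By Lemma \ref{leminfty} we can drop all $z$ with a vanishing coordinate. For the other $z$ let $\Theta=\operatorname{diag}(z)$.
The map $(M,W,z)\mapsto(\Theta M\Theta,\Theta^{-1}W,z)$ identifies this part of $\widetilde{I}$ with the product of $I(\one)$ and a torus of dimension $h$. Hence $[\widetilde{I}]\equiv(-1)^h[I(\one)]$.

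Next we project to $(M,W)$. If $\br{a'b'c'}\neq0$ the fiber has class $(\LL-1)^3\equiv-1$.
Otherwise $W$ contains a non-zero vector that vanishes at $a',b',c'$, and the fiber has an affine line as a factor.

Comparing the results and using Theorem \ref{thmstress} we obtain
\begin{equation}\label{symmetric}
[\Psi_{\overline{G}-v}]\equiv(-1)^h\LL^2\big[\{(M,W):M\in\sS,\ MW=0,\ \br{abc}\br{a'b'c'}\neq0\}\big]\mod\LL^3.
\end{equation}
Exchanging $v$ and $w$ fixes $H$ and swaps the two minors. So the right hand side is also congruent to $[\Psi_{\overline{G}-w}]$ modulo $\LL^3$.
\end{proof}

\section{The pure condition}\label{sectpure}
To eliminate variables in Corollary \ref{corrigid} we need an equation for the placements with a self-stress. This is the pure condition of \cite{WW}.
We include a construction because we need it over $\ZZ$. Let $X$ be a $\sV\times3$ matrix with columns $x,y,z$ and rows $X_i$.

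\begin{lem}\label{lempure}
There is a polynomial $\Gamma\in\ZZ[X]$ with the following properties.
\begin{enumerate}
\item If $X$ has rank 3 over a field $k$, then $\Gamma(X)\neq0$ if and only if the column space of $X$ has no non-zero stress.
\item $\Gamma(Xg)=\det(g)^{h-2}\,\Gamma(X)$ for $g\in GL_3$.
\item $\Gamma$ is homogeneous of degree $\deg_H(i)-1$ in the row $X_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the linear maps
$$
R:\sS\to k^{\sV\times3},\ M\mapsto MX,\qquad B:k^{\sV\times3}\to k^3,\ X'\mapsto\sum_iX_i\times X'_i,
$$
where $\times$ is the cross product. They are matrices of sizes $3h\times(3h-3)$ and $3\times3h$. Because $M$ is symmetric we have $BR=0$.
If $X$ has rank 3 then $B$ is surjective and its kernel has dimension $3h-3$.

First let $k=\QQ(X)$ and let $U$ be a $3h\times3$ matrix. The determinant of the square matrix $(R|U)$ is an alternating form in the columns of $U$. It vanishes if one of them is in $\ker B$. Therefore
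\begin{equation}\label{Gamma}
\det(R|U)=\Gamma\,\det(BU)
\end{equation}
with some $\Gamma\in\QQ(X)$ which is independent of $U$. For suitable unit vectors as columns of $U$, the determinant of $BU$ is $z_i(x_iy_j-y_ix_j)$ or $x_i(y_iz_j-z_iy_j)$, where $i\neq j$.
These two polynomials are coprime in $\ZZ[X]$. Hence $\Gamma\in\ZZ[X]$, and (\ref{Gamma}) holds over every field.

For (1) choose $U$ with $\det(BU)\neq0$. Its columns span a complement of $\ker B$, so $\det(R|U)\neq0$ if and only if $R$ is injective.

For (2) we multiply $X$ and each column of $U$, read as a $\sV\times3$ matrix, by $g$ from the right. The determinants in (\ref{Gamma}) acquire the factors $\det(g)^h$ and $\det(g)^2$.

For (3) let $\Theta=\operatorname{diag}(\theta_i)$. We replace $X$ by $\Theta X$ and apply $\Theta^{-1}$ to each column of $U$. This does not change $BU$.
From $M\Theta X=\Theta^{-1}(\Theta M\Theta)X$ we see that $\det(R|U)$ acquires the factor $\prod_i\theta_i^{-3}\theta_i^{\deg_H(i)+2}$.
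\end{proof}

We put $\Phi=\br{abc}\,\Gamma$. This polynomial is homogeneous of degree $h-1$ in each column of $X$ and of degree $\deg_G(i)-1$ in the row $X_i$.
For $z\in\FF_q^\sV$ let $n(z)$ be the number of three-dimensional spaces $W\subseteq\FF_q^\sV$ with $z\in W$ and $\Phi\neq0$. Corollary \ref{corrigid} becomes
\begin{equation}\label{c2n}
c_2^{(q)}(G)\equiv-n(\one).
\end{equation}

\section{Initial reductions}\label{sectini}
In this section we prove Theorem \ref{thmdim}. Let $G$ be a primitive graph with $h\geq6$ loops which is not a wheel.
By primitivity $G$ is simple and connected, it has $h+1$ vertices, and all degrees are at least 3. From $\sum_i(4-\deg_G(i))=4$ we get $t\geq4$, with equality if and only if all degrees are at most 4.

\begin{lem}
Some 3-valent vertex of $G$ has at most one 3-valent neighbor.
\end{lem}
\begin{proof}
Otherwise there is an induced cycle of 3-valent vertices. Let $r$ be its length. Deleting its vertices leaves a graph with $h-r+1$ vertices and $2(h-r)$ edges, and hence with at least $h-r$ loops.
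Primitivity forces $r=h$. But then $G$ is a wheel.
\end{proof}

We take this vertex as $w$. Let $\sT\subseteq\sV$ be the set of the other $t-1$ vertices of degree 3 in $G$. We label the neighbors of $w$ such that $a,b\notin\sT$.
We choose three vertices $u_1,u_2,u_3\in\sT$, with $u_3=c$ if $c\in\sT$.

First we move the vertices of $\sT$ to infinity.

\begin{lem}\label{lemmove}
Let $\zeta_i=0$ for $i\in\sT$ and $\zeta_i=1$ for $i\in\sV\setminus\sT$. Then $n(\one)\equiv n(\zeta)$.
\end{lem}
\begin{proof}
It suffices to show that for $i\in\sT$ and $z_a=1$ the residue of $n(z)$ does not depend on $z_i$.
If $W$ contains the unit vector at $i$, we can take this vector as a column of $X$. Then $\Phi=0$, because $\Phi$ has degree $h-1>2$ in this column and degree 2 in $X_i$.

So, we only need to count spaces $W$ which project isomorphically onto a subspace of $\FF_q^{\sV\setminus i}$.
We fix this subspace and a basis of it whose third vector is the projection of $z$. The spaces $W\ni z$ above it correspond to the rows $X_i=(x_i,y_i,z_i)$ with arbitrary $x_i,y_i$.
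As a polynomial in these two variables $\Phi$ has degree $\leq2$, and its part of degree 2 does not depend on $z_i$. The claim follows from Corollary \ref{cortop}.
\end{proof}

Next we fix the affine coordinates. We write $\xi_i=(x_i,y_i)$.

\begin{defn}\label{defgauge}
Let $\Gamma_0$, $\pi$, and $\Phi_0=\pi\Gamma_0$ be the polynomials obtained from $\Gamma$, $\br{abc}$, and $\Phi$ by setting
$$
z=\zeta,\quad\xi_a=(0,0),\quad\xi_{u_1}=(1,0),\quad\xi_{u_2}=(0,1),\quad\xi_{u_3}=(1,1).
$$
\end{defn}

There remain $2h-8$ variables, which fall into $t-3$ groups. Each of the $t-4$ vertices $i\in\sT\setminus\{u_1,u_2,u_3\}$ gives a group $\xi_i$.
The last group consists of the $2(h-t)$ coordinates of the vertices outside $\sT\cup\{a\}$.

After setting $z=\zeta$ the polynomial $\Phi$ has total degree $2(h-1)$ in $x,y$ and is a quadratic form in $\xi_i$ for each $i\in\sT$.
Therefore $\Phi_0$ is homogeneous in each group, of degree equal to the size of the group. The factor $\pi$ involves only the last group,
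$$
\pi=\left\{\begin{array}{ll}x_by_c-y_bx_c&\text{if }c\notin\sT,\\x_b-y_b&\text{if }c\in\sT.\end{array}\right.
$$
In the first case $h-t\geq2$ and in the second case $h-t\geq1$. So $\deg\pi<2(h-t)$, and $\Gamma_0$ is homogeneous of positive degree in every group.

\begin{lem}\label{lemeight}
With points counted in $\FF_q^{2h-8}$ we have
\begin{equation}\label{eight}
c_2^{(q)}(G)\equiv-|\Phi_0\neq0|\equiv|\pi=0,\,\Gamma_0\neq0|.
\end{equation}
\end{lem}
\begin{proof}
The second congruence says $|\Gamma_0\neq0|\equiv0$. This follows from Theorem \ref{thmax} because $\deg\Gamma_0<2h-8$.

By (\ref{c2n}) and Lemma \ref{lemmove} it remains to show that $n(\zeta)\equiv|\Phi_0\neq0|$.
A space $W\ni\zeta$ is determined by the plane of its vectors that vanish at $a$. Let $x,y$ be a basis of this plane.
If $\Phi(x,y,\zeta)\neq0$ then the vectors $\xi_{u_1},\xi_{u_2},\xi_{u_3}$ are non-zero. We distinguish three cases.

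Assume that no two of them are parallel. There is a unique basis with $\xi_{u_1}=(1,0)$ and $\xi_{u_2}=(0,1)$. It has $\xi_{u_3}=(\lambda,\mu)$ with $\lambda\mu\neq0$.
We divide the columns $x,y$ by $\lambda,\mu$ and multiply the rows $u_1,u_2$ by $\lambda,\mu$. This preserves the condition $\Phi\neq0$ and leads to the values in Definition \ref{defgauge}.
So, this case contributes $(q-1)^2|\Phi_0\neq0|$.

Assume that exactly two of them are parallel, say $\xi_{u_1}$ and $\xi_{u_2}$. There is a unique basis with $\xi_{u_1}=(1,0)$ and $\xi_{u_3}=(0,1)$. It has $\xi_{u_2}=(\lambda,0)$.
We fix $\lambda$ and $y$. The rows $u_1,u_2$ use up degree 4 in $x$, so $\Phi$ is homogeneous of degree $h-5$ in the $h-4$ remaining entries of $x$. By Theorem \ref{thmax} the contribution is $\equiv0$.

Assume that all three are parallel. The plane contains a unique line of vectors that vanish at $u_1,u_2,u_3$. We fix this line, a generator $y$, and a vertex $s$ with $y_s\neq0$.
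The plane contains a unique $x$ with $x_{u_1}=1$ and $x_s=0$. We also fix $x_{u_2}$ and $x_{u_3}$.
Now $\Phi$ is homogeneous of degree $h-7$ in the $h-5$ remaining entries of $x$ (it is zero if $h=6$). Again the contribution is $\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdim} (2)]
We use the groups of variables as homogeneous coordinates and define
$$
Y=\{\pi=\Gamma_0=0\}\;\subseteq\;Z=\{\pi=0\}\;\subseteq\;(\PP^1)^{t-4}\times\PP^{2(h-t)-1}.
$$
Theorem \ref{thmax}, applied to $\pi$ in the last group, gives $|Z(\FF_q)|\equiv1$. If $\Gamma_0\neq0$ then no group of variables is zero. By (\ref{eight}),
$$
c_2^{(q)}(G)\equiv(q-1)^{t-3}\big(|Z(\FF_q)|-|Y(\FF_q)|\big)\equiv(-1)^d\big(1-|Y(\FF_q)|\big)
$$
for $d=2h-7-t$. This is (\ref{model}).

The scheme $Z$ is the product of $(\PP^1)^{t-4}$ with a hyperplane or a quadric of rank 4. Over $\QQ$ it is irreducible of dimension $d+1$, and $d\geq h-6\geq0$.
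If $\Gamma_0$ vanishes on $Z$ over $\QQ$, then $\pi$ divides $\Gamma_0$ over $\ZZ$ by Gauss's lemma. In this case the $c_2$ is identically zero by (\ref{eight}).
Otherwise $Y$ is an ample divisor on $Z$ over $\QQ$ and has dimension $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdim} (1)]
In each of three cases we define $A,B,C$ and take $\Delta=B^2-4AC$. The number of variables and the degree of $\Delta$ can be read off from the construction.

If $t\geq5$ we choose $i\in\sT\setminus\{u_1,u_2,u_3\}$ and write $\Phi_0=Ax_i^2+Bx_iy_i+Cy_i^2$. By (\ref{eight}) we have $c_2^{(q)}(G)\equiv-(\Phi_0^2)_q$.
The reduction (\ref{case1}) in $x_i$ gives $\Delta y_i^2$, and the reduction (\ref{case2}) in $y_i$ gives $\Delta$. The claim follows from Lemma \ref{lemstep}.

If $t=4$ then all degrees in $G$ are at most 4. By Lemma \ref{lempure} (3), $\Gamma$ has degree $\leq2$ in each of the rows $b$ and $c$.

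Let $t=4$ and $c\in\sT$. We solve $\pi=0$ by $\xi_b=(\lambda,\lambda)$. Then $\Gamma_0$ becomes a polynomial $K=A\lambda^2+B\lambda+C$ of degree $2h-9$ in $2h-9$ variables.
By (\ref{eight}) and Lemma \ref{lemstep} we get $c_2^{(q)}(G)\equiv(K^2)_q\equiv-(\Delta)_q$.

Let $t=4$ and $c\notin\sT$. This case includes all graphs whose completion has no triangle. We write $\Gamma_0=\Gamma_0(\xi_b,\xi_c,\eta)$, where $\eta$ stands for the other $2h-12$ variables.
The total degree of $\Gamma_0$ is $2h-10$. With a pair of variables $\xi$ we set
$$
K=\Gamma_0(\xi,\lambda\xi,\eta)=A\lambda^2+B\lambda+C.
$$
The solutions of $\pi=0$ with $\xi_b\neq0$ are $\xi_c=\lambda\xi_b$. The points with $\xi=0$ contribute a multiple of $q$ to $(K^2)_q$, because there $K$ does not depend on $\lambda$.
From (\ref{eight}) and (\ref{step}) we therefore obtain
$$
c_2^{(q)}(G)\equiv(K^2)_q+|\Gamma_0(0,\xi,\eta)\neq0|\equiv-(\Delta)_q-|A\neq0|+|\Gamma_0(0,\xi,\eta)\neq0|.
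$$
We show that the last two terms cancel. Let $A_0(\xi,\eta)$ be the part of $\Gamma_0(0,\xi,\eta)$ of degree 2 in $\xi$.
For fixed $\eta$, Corollary \ref{cortop} applies in the two variables $\xi$. It gives $|\Gamma_0(0,\xi,\eta)\neq0|\equiv|A_0\neq0|$.

The polynomial $A$ comes from the terms of $\Gamma_0$ of degree 2 in $\xi_c$. If such a term has degree $j$ in $\xi_b$ then it has degree $2h-12-j$ in $\eta$.
So $A$ has degree $\leq2h-12$ in $\eta$, and its part of that degree is $A_0$.
For fixed $\xi$, Corollary \ref{cortop} applies in the variables $\eta$ (if $h=6$ then simply $A=A_0$). It gives $|A\neq0|\equiv|A_0\neq0|$.
\end{proof}

\begin{ex}
Let $\overline{G}$ have the vertices $\ZZ/8\ZZ$, where $i$ is adjacent to $i\pm1$ and $i\pm2$. Then $G=\overline{G}-0$ is the zigzag graph with six loops.
We take $w=2$, $(a,b,c)=(3,4,1)$, and $(u_1,u_2,u_3)=(6,7,1)$. The graph $H$ is built from the triangle $567$ by successively attaching the vertices $4,3,1$ with two edges each. This gives
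$$
\Gamma=\pm\br{567}\br{456}\br{345}\br{137},\qquad\Gamma_0=\pm(y_4-y_5)(x_4y_5-y_4x_5).
$$
We find $\Delta=y_5^2(y_5-x_5)^2$ and $c_2^{(q)}(G)\equiv-(q-1)^2\equiv-1$. The model $Y$ is a triangle of lines. It has $3q$ points, in agreement with (\ref{model}).
\end{ex}

\section{Conjectures and problems}\label{sectconj}
Section 3 in \cite{S} uses the completion conjecture to restrict the search for new $c_2$-invariants in $\phi^4$ theory to one decompletion of each prime ancestor.
By Theorem \ref{thmcompl} this assumption now holds at every prime power.
Completion invariance would also follow from either of two broader conjectures: that the period determines the $c_2$, and (given \cite{PY}) that the values at primes determine the $c_2$.
These are Conjectures 1 and 2 in \cite{S}. We do not prove them.

At primes the $c_2$ is also invariant under the twist identity \cite{Scensus,PY}. Formula (\ref{symmetric}) does not make this symmetry visible.

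\begin{problem}[Twist]
Prove twist invariance of the $c_2$ for all prime powers.
\end{problem}

The bound $2h-11$ is expected to be attained. According to \cite{S}, the $c_2$ of the eight loop graph $P_{8,41}$ conjecturally matches the newform of weight 6 and level 3, which would mean dimension 5.
Theorem \ref{thmdim} gives a model of exactly this dimension. It is an intersection of two hypersurfaces in $\PP^7$ whose degrees add up to 8. We have no proof of a matching lower bound.

\begin{problem}[Sharpness]
Find the newform of weight 6 and level 3 in the cohomology of this model, and prove that the model is minimal.
\end{problem}

The variables of $\Delta$ are coordinates of vertices. We do not claim that $\Delta$ can be reached by Definition \ref{defqdr} from some ordering of the edges.
However, Lemma \ref{lemstep} applies to any discriminant, so quadratic reduction can be continued from $\Delta$ whenever one of its two cases occurs.

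\begin{problem}[Further reductions]
Describe graphically when $\Delta$ admits further reductions, in particular for completed graphs without triangles.
\end{problem}

\end{document}
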